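\documentclass[12pt,reqno]{amsart}
\usepackage{a4wide,amssymb,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{condition}[thm]{Condition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\om}{\omega}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\lla}{\langle\!\langle}
\newcommand{\rra}{\rangle\!\rangle}
\newcommand{\tn}{|\!|\!|}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[A stable limit for an anharmonic chain]{A stable limit theorem for the energy of a strongly anharmonic chain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a chain of oscillators with a harmonic stretching energy and an anharmonic bending energy, perturbed by random exchanges of neighboring momenta. For every temperature and noise intensity we prove that the equilibrium energy fluctuations converge, on the time scale $n^{3/2}$, to the Ornstein--Uhlenbeck process associated with the fractional heat equation $\partial_tu=-\theta|\Delta|^{3/4}u$, and we compute $\theta$. Thus the heat peak has the $3/2$-stable shape predicted by the continuous time random walk of a single phonon, while the sound peaks are diffusive. Earlier results of this kind concern harmonic chains, or anharmonicities that vanish with the scaling parameter. Here the anharmonicity is fixed and of arbitrary strength, and it need not be convex.
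\end{abstract}

\maketitle

\section{Introduction}

Continuous time random walks (CTRW) \cite{mw} are the usual probabilistic description of anomalous transport. In kinetic theory the walker carries an internal state, which is a Markov chain, and long waiting times occur because the collision rate vanishes at some states. Jara, Komorowski and Olla \cite{jko1} proved stable limit theorems for additive functionals of such chains; see \cite{mmm} for an analytic approach. Jara and Komorowski \cite{jk} extended the theory to CTRW with heavy tailed renewal times, and applied it to a Lindblad equation for one quantum particle.

The basic example is a phonon in a harmonic chain with a momentum conserving noise \cite{bos}. A phonon with a small wave number $q$ travels at the speed of sound for a time of order $q^{-2}$. Its flights have tails of index $3/2$, so its position is asymptotically $3/2$-stable. This suggests that the energy density solves
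\begin{equation}\label{heat}
\partial_tu=-\theta|\Delta|^{3/4}u .
\end{equation}

The question behind these results is whether such a law holds in an interacting system, where there is no walker and no autonomous Markov chain. For harmonic chains, \eqref{heat} was derived directly from the microscopic dynamics in \cite{jko2}, and a skew version of it in \cite{bgj}. Both proofs use closed equations for the second moments. The result was extended in \cite{bgjs} to a quartic perturbation whose strength tends to zero as a power of the scaling parameter. In \cite{gh,ho} the nonlinearity also vanishes in the limit. For an anharmonicity of fixed strength, the results known to us are bounds on the Green--Kubo function \cite{bbo,bg}, limits on the Euler time scale \cite{ox}, and a diffusive limit for a noise that does not conserve momentum \cite{os}. Nonlinear fluctuating hydrodynamics \cite{spohn} predicts a $3/2$-stable heat peak and diffusive sound peaks when the self-coupling of the sound modes vanishes.

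In this paper we prove this prediction for the chains with Hamiltonian
\begin{equation}\label{ham}
\sum_x\Big[\frac{p_x^2}{2}+\frac{(u_{x+1}-u_x)^2}{2}+W(u_{x+1}-2u_x+u_{x-1})\Big]
\end{equation}
and random exchanges of neighboring momenta. The bending potential $W$ is any smooth even function that is bounded below and has derivatives of polynomial growth. Examples are $W(s)=gs^4$ and $W(s)=g(s^2-1)^2$ with any $g>0$. Theorem \ref{main} states that the energy fluctuations obey \eqref{heat} with
$$
\theta=\frac{1}{2\sqrt{2\gamma}\,c_v},
$$
where $\gamma$ is the exchange rate and $c_v$ is the heat capacity. Theorem \ref{sound} describes the sound peaks. There is no small parameter, the Gibbs measure is neither Gaussian nor a product, and the moment equations do not close. To our knowledge this is the first derivation of a fractional heat equation for an oscillator chain whose anharmonicity does not vanish in the limit.

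The form of \eqref{ham} matters. A uniform stretch does not change the bending energy, so the tension is a linear function of the mean stretch. We do not treat the Fermi--Pasta--Ulam--Tsingou chain, whose stretching energy is anharmonic and whose heat peak is generically expected to be $5/3$-stable \cite{spohn}. Our results concern equilibrium fluctuations, and we do not prove a nonlinear hydrodynamic limit. That interactions which decouple from the slow modes should leave L\'evy transport intact has been argued, for quantum chains, in \cite{wrgv}.

The proof starts from a corrector that is quadratic in the sound modes, an idea taken from \cite{bgj,jko2}. The anharmonicity produces an error which is the product of a sound mode and the bending stress. Its $L^2$ norm is too large by a factor $n^{1/4}$. Using the damping of the sound mode brings it down exactly to the order of the main term, and no further. The new step, Proposition \ref{two}, shows that this critical term vanishes by a qualitative ergodic property of the chain. That property is a linearized form of the theorem of Fritz, Funaki and Lebowitz \cite{ffl}, and we prove it in Appendix \ref{appB}. No spectral gap or sector condition for the dynamics is used.

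\section{Preliminaries and statements of the main results}

\subsection{The chain}

Let $\Z_n=\Z/n\Z$. A configuration is $(r_x,p_x)_{x\in\Z_n}\in\R^{2n}$, where $r_x$ stands for the stretch $u_{x+1}-u_x$. We write $\nabla f_x=f_{x+1}-f_x$ and assume the following.

\begin{condition}\label{cond}
The function $W\in C^\infty(\R)$ is even and bounded below, and each of its derivatives has at most polynomial growth.
\end{condition}

The energy, the bending stress and the tension are
$$
e_x=\frac{p_x^2+r_x^2}{2}+W(\nabla r_x),\qquad v_x=W'(\nabla r_x),\qquad
\sigma_x=\partial_{r_x}H=r_x+v_{x-1}-v_x,
$$
where $H=\sum_xe_x$. Let $J_xf$ be the function $f$ with $p_x$ and $p_{x+1}$ exchanged. For $\gamma>0$ the generator of the dynamics is $L=A+S$, with
$$
A=\sum_x\big[\nabla p_x\,\partial_{r_x}+(\sigma_x-\sigma_{x-1})\partial_{p_x}\big],\qquad S=\gamma\sum_x(J_x-1).
$$
The level sets of $H$ are compact, so the process is defined for all times. It conserves $\sum r_x$, $\sum p_x$ and $H$.

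\subsection{The equilibrium state}

Fix a temperature $T>0$ and start the process from the invariant probability measure $\mu_n\propto e^{-H/T}dr\,dp$. We denote by $\la\cdot,\cdot\ra$ and $\|\cdot\|$ the scalar product and the norm of the complex space $L^2(\mu_n)$, and by $P_t$ the transition semigroup. The operator $A$ is skew-adjoint, and $S$ is bounded and self-adjoint. Hence $L$ and $A$ have the same domain, on which
$$
D(f):=-\mathrm{Re}\la f,Lf\ra=\frac\gamma2\sum_x\|J_xf-f\|^2 .
$$

The measures $\mu_n$ converge locally to a measure $\mu$ on $(\R^2)^\Z$, see Appendix \ref{appA}. Under $\mu$ the $p_x$ are independent Gaussian variables, and $\{r_x\}$ is a stationary Markov chain independent of them. Put
$$
\chi=\sum_{x\in\Z}\Cov_\mu(e_0,e_x),\qquad c_v=\frac{\chi}{T^2},\qquad \theta=\frac1{2\sqrt{2\gamma}\,c_v}.
$$
Note that $1/2\le c_v<+\infty$.

Let $\cC_r$ be the space of smooth functions of finitely many $r_x$ all of whose derivatives have polynomial growth. Let $\cC$ be the space of polynomials in the $p_x$ with coefficients in $\cC_r$. For large $n$ we regard its elements as functions on $\R^{2n}$. We denote the shifts by $\tau_x$, and $\bar f$ is $f$ minus its mean. For $q\in(2\pi/n)\Z$ let
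$$
\hat f(q)=n^{-1/2}\sum_{x\in\Z_n}e^{iqx}\tau_x\bar f .
$$
We write $\hat r,\hat p,\hat e,\hat v$ when $f=r_0,p_0,e_0,v_0$.

\subsection{Convergence of the energy field}

For a smooth function $\varphi$ on $\mathbb T=\R/\Z$ define
$$
Y^{(n)}_t(\varphi)=n^{-1/2}\sum_{x\in\Z_n}\varphi(x/n)\,\bar e_x(n^{3/2}t).
$$

\begin{thm}\label{main}
Suppose that Condition \ref{cond} holds, and let $\gamma,T>0$.

i) For every $m\in\Z$ and $t\ge0$, with $k=2\pi m/n$,
$$
\lim_{n\to+\infty}\big\|P_{n^{3/2}t}\,\hat e(k)-e^{-\theta|2\pi m|^{3/2}t}\,\hat e(k)\big\|=0 .
$$

ii) The finite dimensional distributions of $Y^{(n)}_t(\varphi)$, indexed by $t\ge0$ and by real $\varphi\in C^\infty(\mathbb T)$ with zero mean, converge to those of the centered Gaussian field with covariance
$$
\E\,Y_t(\varphi)Y_s(\psi)=\chi\int_{\mathbb T}\varphi\;e^{-\theta|t-s||\Delta|^{3/4}}\psi\,dy .
$$
\end{thm}

Let $\{Z_t,\,t\ge0\}$ be the symmetric stable process with $\E e^{i\xi Z_t}=e^{-t|\xi|^{3/2}}$. Expanding $\varphi$ in a Fourier series, we obtain from part i) the shape of the heat peak.

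\begin{corollary}
For every smooth $1$-periodic function $\varphi$ and every $t\ge0$,
$$
\lim_{n\to+\infty}\sum_{x\in\Z_n}\varphi(x/n)\Cov\big(e_x(n^{3/2}t),e_0(0)\big)=\chi\,\E\varphi(Z_{\theta t}).
$$
\end{corollary}

{\bf Remark.} The anharmonicity enters the limit only through $c_v$, which equals $1$ when $W=0$. Long waves are emitted at a rate set by the local temperature, and $c_v$ converts temperature into energy.

\subsection{The sound modes}

For $|q|<\pi$ let
$$
\om(q)=2\sin(q/2),\qquad\Psi_\pm(q)=\hat p(q)\pm e^{iq/2}\hat r(q).
$$
These modes travel with unit speed and relax on the diffusive time scale.

\begin{thm}\label{sound}
Under the assumptions of Theorem \ref{main}, for $m\ne0$, $k=2\pi m/n$ and $t\ge0$,
$$
\lim_{n\to+\infty}\big\|e^{\pm i\om(k)n^2t}P_{n^2t}\Psi_\pm(k)-e^{-2\pi^2m^2\gamma t}\Psi_\pm(k)\big\|=0 .
$$
\end{thm}

\section{The proofs of Theorems \ref{main} and \ref{sound}}

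The case $m=0$ of part i) is the conservation of energy. From now on $m\neq0$ is fixed and $k=2\pi m/n$. Sums over $q$ run over $(2\pi/n)\Z\cap(-\pi,\pi]$. Constants do not depend on $n$. Unless stated otherwise, they may depend on the local functions and cutoffs involved.

\subsection{Static estimates and ergodicity}

For $f,g\in\cC$ let $\lla f,g\rra=\sum_{x\in\Z}\Cov_\mu(f,\tau_xg)$ and $\|f\|_*^2=\lla f,f\rra$. This seminorm vanishes on constants and on gradients $\tau_1f-f$. The first lemma collects standard facts on one dimensional Gibbs measures. Its proof is recalled in Appendix \ref{appA}.

\begin{lemma}\label{static}
i) For $f_1,\dots,f_j\in\cC$, the joint cumulant of $\tau_{x_1}f_1,\dots,\tau_{x_j}f_j$ under $\mu_n$ is bounded by $Ce^{-c\,\mathrm{diam}\{x_1,\dots,x_j\}}$, and it converges to the cumulant under $\mu$. In particular $\|\hat f(q)\|\to\|f\|_*$ as $n\to+\infty$ and $q\to0$.

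ii) For $f,g\in\cC$ and $j<+\infty$, under $\mu_n$ and under $\mu$,
$$
\Big\|\sum_x\alpha_x\tau_x\bar f\Big\|_{L^j}^2\le C\sum_x|\alpha_x|^2,\qquad
\Var\Big(\sum_{x,y}h(x,y)\,\tau_x\bar f\,\tau_y\bar g\Big)\le C\sum_{x,y}|h(x,y)|^2 .
$$

iii) If $f\in L^2(\mu)$ depends only on $r_x$, $|x|\le N$, where $N\ge1$, then $\|f\|_*^2\le CN\|f\|^2_{L^2(\mu)}$ with $C$ independent of $f$ and $N$. If $f\in\cC_r$ and $j<+\infty$, then $\|\mu(\bar f\,|\,r_x,|x|>N)\|_{L^j(\mu)}\le Ce^{-cN}$.
\end{lemma}

Let $\partial_x^*=-\partial_{r_x}+\sigma_x/T$ be the adjoint of $\partial_{r_x}$, and put
$$
\delta_x=\partial_{r_{x-1}}-\partial_{r_x},\qquad \delta_x^*=\partial_{x-1}^*-\partial_x^* .
$$
For $f\in\cC_r$ define
$$
f'=\sum_x\partial_{r_0}\tau_xf,\qquad \tn f\tn=\|f\|_*+\|f'\|_{L^2(\mu)} .
$$
Finally, let $\cN$ be the linear span of all $Af$ and $f-J_xf$, with $f\in\cC$ and $x\in\Z$. The next two lemmas are proved in Appendix \ref{appB}.

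\begin{lemma}\label{approx}
If $f\in\cC_r$, then $f-\mu(f')r_0$ can be approximated in the seminorm $\tn\cdot\tn$ by finite sums $\sum_x\delta_x^*g_x$ with $g_x\in\cC_r$.
\end{lemma}

\begin{lemma}\label{ergodic}
If $f\in\cC$ is $\lla\cdot,\cdot\rra$-orthogonal to $r_0$, $p_0$ and $e_0$, then it can be approximated in the seminorm $\|\cdot\|_*$ by elements of $\cN$.
\end{lemma}

The maps $r\mapsto-r$ and $p\mapsto-p$ preserve $\mu_n$. Therefore $r_0,p_0,v_0$ are centered, $\hat r(k),\hat p(k),\hat e(k)$ are mutually orthogonal, and so are $r_0,p_0,e_0$ for $\lla\cdot,\cdot\rra$. The reflection
\begin{equation}\label{refl}
(r_x,p_x)\mapsto(r_{1-x},p_{1-x})
\end{equation}
preserves $\mu_n$ and the three conserved sums, and it changes the sign of $v_0$. So $v_0$ is orthogonal to $r_0,p_0,e_0$.

\subsection{Negligible terms}

We call a sequence $U=U_n$ in the domain of $L$ \emph{admissible} if
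$$
\sup_n\big(\|U\|+n^{3/4}D(U)^{1/2}+n\|LU\|\big)<+\infty .
$$
For example $\hat r(k),\hat p(k),\hat e(k)$ are admissible, because $Lr_0,Lp_0,Le_0$ are gradients and the three Dirichlet forms are $O(n^{-2})$. A sequence $X=X_n$ is \emph{negligible} if $n^{3/2}\la U,X\ra\to0$ for every admissible $U$.

If $J_xX_x=-X_x$ for each $x$, then $\la U,X_x\ra=\frac12\la U-J_xU,X_x\ra$, and so
\begin{equation}\label{odd}
\Big|\Big\la U,\sum_xX_x\Big\ra\Big|\le(2\gamma)^{-1/2}D(U)^{1/2}\Big(\sum_x\|X_x\|^2\Big)^{1/2}.
\end{equation}
Since $\la U,AG\ra=-\la LU,G\ra+\la SU,G\ra$, we also have
\begin{equation}\label{exact}
|\la U,AG\ra|\le\|LU\|\,\|G\|+D(U)^{1/2}D(G)^{1/2}.
\end{equation}
Consequently $X$ is negligible in each of the following cases:
\begin{itemize}
\item[(a)] $\|X\|=o(n^{-3/2})$;
\item[(b)] $X=\sum_xX_x$, with $J_xX_x=-X_x$ and $\sum_x\|X_x\|^2=o(n^{-3/2})$;
\item[(c)] $X=AG$, with $\|G\|=o(n^{-1/2})$ and $D(G)=o(n^{-3/2})$.
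\end{itemize}

The next statement is a Boltzmann--Gibbs principle, in the sense of \cite{br}.

\begin{lemma}\label{bg}
If $f\in\cC$ is orthogonal to $r_0,p_0,e_0$ and $U$ is admissible, then $\la U,\hat f(k)\ra\to0$.
\end{lemma}

\begin{proof}
For $f\in\cN$ this follows from \eqref{odd} and \eqref{exact}, because $\|\hat g(k)\|$ and $D(\hat g(k))$ are bounded for $g\in\cC$. For any $f$ we have $\limsup|\la U,\hat f(k)\ra|\le\|f\|_*\sup_n\|U\|$. Now apply Lemma \ref{ergodic}.
\end{proof}

To a symbol $b(q)$ we associate the kernel $K(y)=n^{-1}\sum_qb(q)e^{iqy}$, and we write $(K\star g)_x=\sum_yK(y)\tau_{x+y}\bar g$. For $f,g\in\cC$ define the bilinear field
$$
B[K;g,f]=n^{-1/2}\sum_qb(q)\,\hat g(q)\hat f(k-q)=n^{-1/2}\sum_xe^{ikx}(K\star g)_x\,\tau_x\bar f .
$$
It is centered, since $k\ne0$. By Lemma \ref{static},
\begin{equation}\label{bil}
\|B[K;g,f]\|^2\le C\|K\|_2^2=\frac Cn\sum_q|b(q)|^2 .
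\end{equation}
We shall often use the following consequence of \eqref{bil} and (a):
\begin{itemize}
\item[(d)] a bilinear field whose symbol is $O(n^{-3/2})$ and is supported on $O(n^{1/2})$ frequencies is negligible.
\end{itemize}

The anharmonicity produces symbols of order $n^{-1}$, which (d) does not cover. They are handled by the following result, proved in Section \ref{sec4}.

\begin{prop}\label{two}
Let $\tilde b\in C_c^\infty(\R)$ be even, with $\tilde b(0)=0$, and let $K$ be the kernel with symbol $b(q)=|k|\,\tilde b(q|k|^{-1/2})$. Then $B[K;p_0,v_0]$ and $B[K;r_0,v_0]$ are negligible.
\end{prop}

\subsection{The corrector}

Let $\vartheta=\theta|2\pi m|^{3/2}$, and abbreviate $\hat e=\hat e(k)$.

\begin{lemma}\label{corr}
For each $M\ge1$ there is an admissible sequence $F$ such that $\|F-\hat e\|\to0$ and
\begin{equation}\label{LF}
LF=-n^{-3/2}\vartheta_M\,\hat e+\mathcal R+\text{a negligible term}.
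\end{equation}
Here $|\vartheta_M-\vartheta|\le C/M$ and $|\la U,\mathcal R\ra|\le CM^{-1/2}n^{-3/4}D(U)^{1/2}$ for all $U$, with $C$ independent of $M$.
\end{lemma}

\begin{proof}
We write $X\simeq X'$ if $X-X'$ is negligible.

{\bf Step 1. The energy current.} For any sequence $\phi_x$, summation by parts gives
$$
A\sum_x\phi_xe_x=-\sum_x\nabla\phi_x\,p_{x+1}r_x-\sum_xv_x\big[(\phi_{x+2}-\phi_x)\nabla p_{x+1}+\nabla\nabla\phi_x\,p_{x+1}\big].
$$
Take $\phi_x=n^{-1/2}e^{ikx}$. The terms $v_x\nabla p_{x+1}$ are odd under $J_{x+1}$, and their contribution is negligible by (b). The last sum and $S\hat e$ have norms $O(n^{-2})$. Hence
\begin{equation}\label{Le}
L\hat e\simeq n^{-1/2}\sum_qa(q)\,\hat p(q)\hat r(k-q),\qquad a(q)=(1-e^{ik})e^{-iq}.
\end{equation}

Fix a smooth, even, compactly supported function $\zeta$ with $0\le\zeta\le1$ and $\zeta=1$ on $[-1,1]$. Let $\zeta_q=\zeta(qM^{-1}|k|^{-1/2})$ and
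$$
\mathcal R=n^{-1/2}\sum_qa(q)(1-\zeta_q)\,\hat p(q)\hat r(k-q).
$$
The summands are orthogonal eigenfunctions of $S$, with eigenvalues $-\gamma\om(q)^2$. Therefore
$$
|\la U,\mathcal R\ra|^2\le D(U)\,\frac Cn\sum_{|q|\ge M|k|^{1/2}}\frac{k^2}{q^2}\le\frac{C}{Mn^{3/2}}\,D(U).
$$
On the support of $\zeta_q$, which has $O(n^{1/2})$ points, $a(q)=-ik+O(n^{-3/2})$. By (d),
\begin{equation}\label{Le2}
L\hat e\simeq\mathcal R-ik\,n^{-1/2}\sum_q\zeta_q\,\hat p(q)\hat r(k-q).
\end{equation}

{\bf Step 2. Pairs of sound modes.} Put $P=\hat p(q)$, $R=e^{iq/2}\hat r(q)$, $V=e^{iq}\hat v(q)$ and $\om=\om(q)$, so that $\Psi_\pm=P\pm R$. The equations of motion give
\begin{equation}\label{modes}
AR=-i\om P,\qquad AP=-i\om R+\om^2V,\qquad SR=0,\qquad SP=-\gamma\om^2P,
\end{equation}
and
\begin{equation}\label{jump}
(J_x-1)P=-i\om\,n^{-1/2}e^{iq(x+1/2)}\nabla p_x .
\end{equation}
In this proof a prime means evaluation at $k-q$ instead of $q$. Let $Z_\pm=\Psi_\pm\Psi'_\pm$ and $g=(\nabla p_0)^2$. From \eqref{modes} and \eqref{jump},
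\begin{align*}
LZ_\pm={}&\mp i(\om+\om')Z_\pm-\gamma\big(\om^2P\Psi'_\pm+\om'^2\Psi_\pm P'\big)\\
&+\om^2V\Psi_\pm'+\om'^2\Psi_\pm V'-\gamma\om\om'e^{ik/2}n^{-1/2}\hat g(k).
\end{align*}
On the support of $\zeta_q$ we have $\om+\om'=k+O(n^{-2})$. Each of $\om^2$, $\om'^2$ and $-\om\om'$ equals $q^2+O(n^{-3/2})$. Moreover $P\Psi_\pm'+\Psi_\pm P'=Z_\pm+PP'-RR'$. Thus, up to errors $O(n^{-3/2})$ in the coefficients of the bilinear terms and of $n^{-1/2}\hat g(k)$,
\begin{equation}\label{LZ}
LZ_\pm=-(\gamma q^2\pm ik)Z_\pm-\gamma q^2(PP'-RR')+q^2(V\Psi_\pm'+\Psi_\pm V')+\gamma q^2n^{-1/2}\hat g(k).
\end{equation}

Define
$$
w_\pm(q)=\mp\frac{ik}{4}\,\frac{\zeta_q}{\gamma q^2\pm ik},\qquad
F=\hat e+n^{-1/2}\sum_q\big(w_+Z_++w_-Z_-\big).
$$
Each $w_\pm$ is a fixed smooth, even, compactly supported function of $q|k|^{-1/2}$. By \eqref{bil} and \eqref{LZ}, $\|F-\hat e\|=O(n^{-1/4})$ and $\|LF\|=O(n^{-1})$. By \eqref{jump},
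\begin{equation}\label{JF}
(J_x-1)F=n^{-1/2}e^{ikx}\big(\nabla p_x\,\Xi_x+\rho_x\big),\qquad \Xi_x=(K^1\star p_0)_x+(K^2\star r_0)_x .
\end{equation}
Here $\|\rho_x\|_{L^j}=O(n^{-1})$ for every $j$, and the symbols of $K^1,K^2$ are $O(n^{-1/2})$ and supported on $O(n^{1/2})$ frequencies. Hence $\|K^i\|_\infty=O(n^{-1})$ and $\|\Xi_x\|_{L^j}=O(n^{-3/4})$. It follows that $D(F)=O(n^{-3/2})$, so $F$ is admissible.

{\bf Step 3. The four terms in \eqref{LZ}.} We multiply \eqref{LZ} by $n^{-1/2}w_\pm$ and sum over $q$ and the two signs. The errors in the coefficients are negligible by (d) and (a). By (d) we may also omit the phases in $R$ and $V$, and exchange $q$ with $k-q$, in any symbol that is $|k|$ times a fixed smooth, even, compactly supported function of $q|k|^{-1/2}$.

The first term gives
$$
\frac{ik}{4}\,n^{-1/2}\sum_q\zeta_q(Z_+-Z_-)=\frac{ik}{2}\,n^{-1/2}\sum_q\zeta_q(PR'+RP').
$$
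Up to a negligible term, this cancels the sum in \eqref{Le2}.

For the second term let $G=n^{-1/2}\sum_qq\,(w_++w_-)RP'$. Then $\|G\|=O(n^{-3/4})$ and $D(G)=O(n^{-5/2})$, so $AG$ is negligible by (c). By \eqref{modes}, $A(RP')$ equals $-iq(PP'-RR')$ plus bilinear terms with coefficients $O(n^{-1})$. Hence
$$
n^{-1/2}\sum_qq^2(w_++w_-)(PP'-RR')\simeq iAG\simeq0 .
$$

The third term is negligible by Proposition \ref{two}, applied to $b=q^2w_\pm$.

The fourth term equals $\hat g(k)$ times
$$
\frac1n\sum_q\gamma q^2(w_++w_-)=-\frac1n\sum_q\frac{\zeta_q}{2}\,\frac{\gamma q^2k^2}{\gamma^2q^4+k^2}=-|k|^{3/2}\big(c_M+o(1)\big),
$$
where
$$
c_M=\frac1{4\pi}\int_\R\zeta(u/M)\frac{\gamma u^2\,du}{\gamma^2u^4+1}=\frac1{4\sqrt{2\gamma}}+O(M^{-1}).
$$
The function $g$ is orthogonal to $r_0$ and $p_0$, and $\lla g,e_0\rra=2T^2$. By Lemma \ref{bg}, $n^{-3/2}\hat g(k)\simeq n^{-3/2}(2/c_v)\hat e$. This proves \eqref{LF}, with $\vartheta_M=2c_M|2\pi m|^{3/2}/c_v$.
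\end{proof}

\subsection{The proof of part i) of Theorem \ref{main}}

Let
$$
U=(1+\vartheta)(1-n^{3/2}L)^{-1}\hat e .
$$
The quantities $\|U\|$, $n^{3/2}D(U)$ and $n^{3/2}\|LU\|$ are bounded. So $U$ is admissible, and so is $G=U-F$. We have
$$
(1-n^{3/2}L)G=(\hat e-F)+\vartheta\hat e+n^{3/2}LF .
$$
Take the scalar product with $G$ and use Lemma \ref{corr}. This gives
$$
\|G\|^2+n^{3/2}D(G)\le CM^{-1}\|G\|+CM^{-1/2}n^{3/4}D(G)^{1/2}+o(1),
$$
with $C$ independent of $M$. Therefore
\begin{equation}\label{UF}
\limsup_{n\to+\infty}\big(\|U-F\|^2+n^{3/2}D(U-F)\big)\le C/M .
\end{equation}
Since $U$ does not depend on $M$ and $\|F-\hat e\|\to0$, we conclude that
\begin{equation}\label{eig}
\|U-\hat e\|\to0,\qquad \|n^{3/2}LU+\vartheta U\|=(1+\vartheta)\|U-\hat e\|\to0 .
\end{equation}
Part i) follows by integrating the derivative of $e^{\vartheta t}P_{n^{3/2}t}U$. \qed

\subsection{The proof of part ii) of Theorem \ref{main}}

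By part ii) of Lemma \ref{static} it suffices to consider trigonometric polynomials, that is, finitely many modes $m\ne0$. We indicate the mode by a subscript. Note that $F_{-m}$ is the complex conjugate of $F_m$.

For $G$ in the domain of $L$, let $\mathcal M^G_t$ be its Dynkin martingale for the process with generator $n^{3/2}L$. Then $\E|\mathcal M^G_t|^2=2tn^{3/2}D(G)$. The predictable bracket of $\mathcal M^{F_m}$ and the conjugate of $\mathcal M^{F_l}$ is the time integral of
$$
\Gamma_{ml}=\gamma n^{3/2}\sum_x(J_x-1)F_m\;\overline{(J_x-1)F_l}.
$$
We claim that, for fixed $M$,
\begin{equation}\label{conc}
\Gamma_{ml}-\mu_n(\Gamma_{ml})\to0\quad\text{in }L^1(\mu_n).
\end{equation}

Insert \eqref{JF}. The terms containing $\rho_x$ are $O(n^{-1/4})$ in $L^1$. What remains is
$$
\gamma n^{1/2}\sum_x(2T+h_x)Q_x,\qquad h_x=(\nabla p_x)^2-2T,\qquad Q_x=e^{2\pi i(m-l)x/n}\,\Xi_{m,x}\overline{\Xi_{l,x}} .
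$$
In the Fourier basis, $\sum_xQ_x$ is a quadratic form with $O(n^{1/2})$ nonzero entries, each of size $O(n^{-1})$. By Lemma \ref{static}, the variance of $n^{1/2}\sum_xQ_x$ is $O(n^{-1/2})$.

Next, $\mu_n(h_xh_yQ_x\overline{Q_y})=O(n^{-3})$ for all $x,y$. If the bonds at $x$ and $y$ are disjoint, then $h_x$ and $h_y$ are second order Hermite polynomials of independent Gaussian variables. Four integrations by parts then differentiate all four factors $\Xi$, and the expectation is $O(\max_i\|K^i\|_\infty^4)=O(n^{-4})$. Hence the second moment of $n^{1/2}\sum_xh_xQ_x$ is $O(n^{-1})$, and \eqref{conc} follows.

By \eqref{JF} we also have the Lyapunov condition
\begin{equation}\label{lyap}
n^{3/2}\sum_x\mu_n\big(|(J_x-1)F_m|^4\big)\to0 .
\end{equation}
Now let $M=M_n$ tend to infinity so slowly that \eqref{conc} and \eqref{lyap} still hold and $n^{3/2}D(U_m-F_m)\to0$. This is possible by \eqref{UF}. By translation invariance, $\mu_n(\Gamma_{ml})=0$ for $m\ne l$ and large $n$. By \eqref{eig},
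$$
\mu_n(\Gamma_{mm})=2n^{3/2}D(F_m)=2n^{3/2}D(U_m)+o(1)\to2\vartheta_m\chi .
$$
The martingale central limit theorem \cite[Theorem 7.1.4]{ek} shows that the $\mathcal M^{F_m}$, $m\ge1$, converge jointly to independent complex Brownian motions with variances $2\vartheta_m\chi t$.

Let $y_m(t)$ be the value of $\hat e(2\pi m/n)$ at time $n^{3/2}t$. By \eqref{eig} and Dynkin's formula for $U_m$,
$$
y_m(t)=e^{-\vartheta_mt}y_m(0)+\int_0^te^{-\vartheta_m(t-s)}d\mathcal M_s^{F_m}+o(1)\quad\text{in }L^2 .
$$
By stationarity we may shift all the times under consideration by a large constant, which makes the first term on the right as small as we wish. Hence the finite dimensional distributions of the $y_m$, $m\ge1$, converge to those of independent stationary complex Ornstein--Uhlenbeck processes with covariances $\chi e^{-\vartheta_m|t-s|}$. This is the assertion. \qed

\subsection{The proof of Theorem \ref{sound}}

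We use \eqref{modes} at $q=k$. The operator $\tilde L=n^2(L\pm i\om)$ generates a contraction semigroup. Let $\lambda=2\pi^2m^2\gamma$ and $F=\Psi_\pm\mp\frac i4\gamma\om\Psi_\mp$. Then
$$
\tilde LF=-\lambda\Psi_\pm+n^2\om^2V+o(1)\quad\text{in }L^2(\mu_n).
$$
Put $U=(1+\lambda)(1-\tilde L)^{-1}\Psi_\pm$. The sequence $G=U-F$ is admissible, because $D(G)=O(n^{-2})$ and $\|LG\|=O(n^{-1})$. By Lemma \ref{bg},
$$
\|G\|^2\le\mathrm{Re}\la G,(1-\tilde L)G\ra=n^2\om^2\,\mathrm{Re}\la G,V\ra+o(1)\to0 .
$$
Thus $\|U-\Psi_\pm\|\to0$ and $\|\tilde LU+\lambda U\|\to0$. We conclude as after \eqref{eig}. \qed

\section{The proof of Proposition \ref{two}}\label{sec4}

The symbol $b$ is supported in $|q|\le Cn^{-1/2}$, and $|b(q)|\le Cq^2$. Let $K_1$ be the kernel with symbol $b_1(q)=b(q)/(1-e^{iq})$, where $b_1(0)=0$. Then $K(y)=K_1(y)-K_1(y+1)$, and
\begin{equation}\label{K}
\begin{gathered}
\|K_1\|_2\le Cn^{-3/4},\qquad\|K\|_2\le Cn^{-5/4},\qquad\|\nabla K\|_2\le Cn^{-7/4},\\
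\|K\|_\infty\le Cn^{-3/2},\qquad\|\nabla K\|_\infty\le Cn^{-2}.
\end{gathered}
\end{equation}
Since $b$ is even, $K_1(0)=K(0)/2$. Hence
\begin{equation}\label{K1}
|K_1(y)|\le C(1+|y|)n^{-3/2}.
\end{equation}
For $a\in\{r,p\}$ and $f\in\cC$ we write $X^a(f)=B[K;a_0,f]$.

\subsection{A reduction}

Suppose first that $U=\hat\xi(k)$, with $\xi\in\{r,p,e\}$. Denote the third cumulant under $\mu_n$ by $\kappa_3$. By \eqref{K} and Lemma \ref{static},
$$
\la U,X^a(v_0)\ra=\sum_{y,z}e^{-ikz}K(y)\,\kappa_3(\xi_z,a_y,v_0)=K(0)\,\kappa_3\Big(\sum_z\xi_z,\sum_ya_y,v_0\Big)+O(n^{-2}).
$$
The last cumulant vanishes by the reflection \eqref{refl}. So the assertion holds for these three sequences.

We may therefore subtract from an admissible $U$ its projection onto them. By Lemma \ref{bg} we then have
\begin{equation}\label{red}
\la U,\hat f(k)\ra\to0\quad\text{for every }f\in\cC .
\end{equation}
Fix such a $U$ and define the seminorms
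$$
\Lambda^a(f)=\limsup_{n\to+\infty}n^{3/2}|\la U,X^a(f)\ra| .
$$
We have to show that $\Lambda^p(v_0)=\Lambda^r(v_0)=0$. By \eqref{red}, in addition to negligible terms we may discard
\begin{itemize}
\item[(e)] any term $c_n\hat f(k)$ with $f\in\cC$ fixed and $c_n=O(n^{-3/2})$.
\end{itemize}

\begin{lemma}\label{l1}
$\Lambda^p$ and $\Lambda^r$ vanish on $\cN$.
\end{lemma}

\begin{proof}
Since $A$ is a derivation, $X^a(Af)=AX^a(f)-B[K;Aa_0,f]$. The function $Aa_0$ is a gradient, so the last term has norm $O(\|\nabla K\|_2)$ and is negligible. Next, $\|X^a(f)\|=O(n^{-5/4})$. An exchange $J_z$ affects only finitely many $\tau_xf$, and it changes $(K\star p_0)_x$ by $-\nabla K(z-x)\nabla p_z$. By Lemma \ref{static},
$$
D(X^a(f))\le C\big(\|K\|_2^2+\|\nabla K\|_2^2\big)=O(n^{-5/2}).
$$
So $AX^a(f)$ is negligible by (c).

Now let $h=f-J_zf$. Then $\tau_xh$ is odd under $J_{x+z}$. Split $(K\star a_0)_x$ into its even and odd parts under $J_{x+z}$. The even parts give a term of type (b), with $\sum_x\|X_x\|^2=O(n^{-5/2})$. The odd part vanishes if $a=r$. If $a=p$ it equals $\frac12\nabla K(z)\nabla p_{x+z}$, which gives a term of norm $O(n^{-2})$.
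\end{proof}

\subsection{The case when the slow factor is the momentum}

The noise damps this factor directly.

\begin{lemma}\label{l2}
$\Lambda^p(f)\le C\|f\|_*$ for all $f\in\cC$, with $C$ independent of $f$.
\end{lemma}

\begin{proof}
Summation by parts gives
$$
X^p(f)=n^{-1/2}\sum_z\nabla p_z\,G_z,\qquad G_z=\sum_xe^{ikx}K_1(z-x+1)\,\tau_x\bar f .
$$
The part of $G_z$ that is odd under $J_z$ involves only bounded values of $z-x$. By \eqref{K1} it contributes finitely many terms of type (e). The even part of $G_z$, multiplied by $\nabla p_z$, is the odd part of $\nabla p_zG_z$. So \eqref{odd} and translation invariance give
\begin{equation}\label{crit}
\Lambda^p(f)\le C\limsup_{n\to+\infty}n^{3/4}\|\nabla p_0\,G_0\| .
\end{equation}
The finitely many terms of $G_0$ that depend on $p_0$ or $p_1$ are $O(n^{-3/2})$ in $L^4$, and the others are independent of $\nabla p_0$. Thus $\|\nabla p_0G_0\|=\sqrt{2T}\,\|G_0\|+O(n^{-3/2})$. Finally,
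$$
\|G_0\|^2=\frac1n\sum_q|b_1(q)|^2\,\|\hat f(k-q)\|^2=\big(\|f\|_*^2+o(1)\big)\|K_1\|_2^2 ,
$$
and the lemma follows from \eqref{K}.
\end{proof}

Since $v_0$ is orthogonal to $r_0,p_0,e_0$, Lemmas \ref{ergodic}, \ref{l1} and \ref{l2} give $\Lambda^p(v_0)=0$.

\subsection{The case when the slow factor is the stretch}

The noise does not act on the stretch. We use the Hamiltonian dynamics to turn it into a momentum. The price is a derivative of $f$.

\begin{lemma}\label{l3}
$\Lambda^r(f)\le C\|f'\|_{L^2(\mu)}$ for all $f\in\cC_r$, with $C$ independent of $f$.
\end{lemma}

\begin{proof}
Let $G=B[K_1;p_0,f]$. Then $\|G\|=O(n^{-3/4})$. Since $f$ does not depend on $p$, we have $D(G)\le C\|K\|_2^2=O(n^{-5/2})$. So $AG$ is negligible by (c). Moreover $A(K_1\star p_0)_x=(K\star\sigma_0)_x$, whence
$$
AG=X^r(f)+B[K;\sigma_0-r_0,f]+B[K_1;p_0,Af].
$$
The middle term is negligible, because $\sigma_0-r_0$ is a gradient. The last term equals
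$$
n^{-1/2}\sum_z\nabla p_z\,G_z,\qquad G_z=\sum_xe^{ikx}(K_1\star p_0)_x\,\partial_{r_z}\tau_xf ,
$$
and only bounded values of $z-x$ occur in $G_z$. The odd part of $(K_1\star p_0)_x$ under $J_z$ is $-\frac12K(z-x)\nabla p_z$. So the odd parts of the $G_z$ contribute terms of type (e). As in \eqref{crit},
$$
\Lambda^r(f)\le C\limsup_{n\to+\infty}n^{3/4}\|\nabla p_0\,G_0\| .
$$
By \eqref{K}, $G_0=(K_1\star p_0)_0\,f'+O(n^{-5/4})$ in $L^4$. Since $p$ is Gaussian and independent of $r$,
$$
\|\nabla p_0\,(K_1\star p_0)_0\,f'\|\le C\|K_1\|_2\,\|f'\|
$$
with $C$ depending only on $T$. It remains to note that $\|f'\|\to\|f'\|_{L^2(\mu)}$.
\end{proof}

In the next lemma a crude splitting of scales suffices, of the kind used in \cite{bbo,gj}.

\begin{lemma}\label{l4}
If $g\in\cC_r$ and $\phi$ is a centered polynomial in the momenta, then $\Lambda^r(g\phi)=0$.
\end{lemma}

\begin{proof}
Let $Q_x=(K\star r_0)_x\,\tau_xg$, so that $X^r(g\phi)=n^{-1/2}\sum_xe^{ikx}Q_x\tau_x\phi$. The mean of $Q_x$ is $O(\|K\|_\infty)$, and it contributes a term of type (e). Put $\hat Q(q)=n^{-1/2}\sum_xe^{iqx}\bar Q_x$. By Lemma \ref{static}, $\|\hat Q(q)\|^2\le C\|K\|_2^2\le Cn^{-5/2}$ uniformly in $q$. It remains to consider
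$$
n^{-1/2}\sum_q\hat\phi(q)\,\hat Q(k-q).
$$
The summands are orthogonal, because $p$ is stationary and independent of $r$. The part with $|q|\le n^{-3/4}$ has squared norm $O(n^{-3/4-5/2})$, so it is negligible by (a).

For the other part let $\psi=\tau_1\phi-\phi$, so that $\hat\phi(q)=\hat\psi(q)/(e^{-iq}-1)$. This part equals $n^{-1/2}\sum_x\tilde Q_x\tau_x\psi$, where the $\tilde Q_x$ depend only on $r$. By Plancherel's identity,
$$
\frac1n\sum_x\|\tilde Q_x\|^2=\frac1n\sum_{|q|>n^{-3/4}}\frac{\|\hat Q(k-q)\|^2}{\om(q)^2}\le Cn^{3/4-5/2}=o(n^{-3/2}).
$$
The polynomial $\tau_1\phi$ is obtained from $\phi$ by finitely many exchanges. Hence $\psi$ is a finite sum of polynomials, each odd under some $J_z$. So this part is negligible by (b).
\end{proof}

We can now finish the proof. For $g\in\cC_r$,
$$
A(p_xg)=-T\delta_x^*g+\sum_y\big(p_xp_y-T1_{[x=y]}\big)\delta_yg .
$$
By Lemmas \ref{l1} and \ref{l4}, $\Lambda^r(\delta_x^*g)=0$. The function $v_0'=W''(\nabla r_{-1})-W''(\nabla r_0)$ has zero mean. Lemmas \ref{approx} and \ref{l3} therefore give $\Lambda^r(v_0)=0$. \qed

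\appendix

\section{The proof of Lemma \ref{static}}\label{appA}

The momenta are independent of each other and of the stretches, so we only discuss the stretches. Let $\mathsf K$ be the operator on $L^2(\R)$ with kernel proportional to
$$
\exp\big\{-\big(r^2/4+W(s-r)+s^2/4\big)/T\big\},
$$
normalized to have norm $1$. The kernel is symmetric and strictly positive, and it has Gaussian decay. By the Perron--Frobenius--Jentzsch theorem, $1$ is a simple eigenvalue with a positive normalized eigenfunction $\psi$, and the rest of the spectrum lies in $[-\varrho,\varrho]$ for some $\varrho<1$. Thus $\mathsf K^d$ is within $O(\varrho^d)$ of the projection onto $\psi$, in the Hilbert--Schmidt norm.

Inserting a local function of polynomial growth between consecutive factors $\mathsf K$ gives a Hilbert--Schmidt operator. The $\mu_n$-expectation of a product of local functions is the trace of a product of such operators and of powers of $\mathsf K$, divided by $\mathrm{Tr}\,\mathsf K^n=1+O(\varrho^n)$. Replacing long powers by the projection proves the convergence to $\mu$. It also shows that the expectation factorizes, up to $O(\varrho^d)$, when the functions form two groups separated by gaps of length at least $d$. Any $j$ points of $\Z_n$ with diameter $\Delta$ can be split in this way with $d\ge\Delta/j$. This gives i).

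By i), the cumulant of order $j\ge2$ of $\sum\alpha_x\tau_x\bar f$ is bounded by $C\sum|\alpha_x|^j\le C\|\alpha\|_2^j$. This gives the first bound in ii). The variance in ii) is a quadratic form in $h$. Its kernel is a sum of two products of covariances and of a fourth cumulant, so it is bounded on $\ell^2$ by Schur's test.

Under $\mu$ the stretches form a reversible Markov chain with invariant density $\psi^2$. Its transition operator $\psi^{-1}\mathsf K\psi$ is unitarily equivalent to $\mathsf K$. So square integrable functions of two half-lines at distance $d$ have correlation at most $\varrho^d$, which gives the first claim in iii). Also, the law of $(r_0,r_d)$ is within $O(\varrho^d)$ of the product of its marginals in total variation. By the Markov property, the joint law of $r_{-N-1}$, the variables of $f$, and $r_{N+1}$ is then within $O(\varrho^N)$ of the product of these three laws. By H\"older's inequality the conditional expectation in iii) is exponentially small in $L^1$. It is bounded in every $L^j$, and interpolation finishes the proof. \qed

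\section{The proofs of Lemmas \ref{approx} and \ref{ergodic}}\label{appB}

In this appendix all expectations are taken under $\mu$. If $f,g\in\cC$ are centered and $I$ is an interval of $N$ integers, then part ii) of Lemma \ref{static} gives
\begin{equation}\label{avg}
\Big\|f\cdot\frac1N\sum_{y\in I}\tau_yg\Big\|_*\le CN^{-1/2}.
\end{equation}

\subsection*{The proof of Lemma \ref{approx}}

We may assume that $f$ is centered.

{\bf Step 1.} We approximate $f$ by finite sums $\sum_z\partial_z^*g_z$. For large $N$ let $\mathcal G_N$ be the $\sigma$-algebra generated by $r_x$, $|x|>N$, and let $f_N=\mu(f|\mathcal G_N)$. This is a smooth function of the two boundary variables $r_{\pm(N+1)}$. Since $v_N$ is $\mathcal G_{N-1}$-measurable,
$$
-T\partial_{r_{N+1}}f_N=\mu(fv_N|\mathcal G_N)-f_N\,\mu(v_N|\mathcal G_N)=\mu(f_{N-1}v_N|\mathcal G_N)-f_N\,\mu(v_N|\mathcal G_N).
$$
A similar formula holds at the other end. By part iii) of Lemma \ref{static}, $\tn f_N\tn\to0$.

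Fix $N$. The function $u=f-f_N$ depends on $r_x$, $|x|\le N+1$, it belongs to the Sobolev space $H^1(\mu)$, and $\mu(u|\mathcal G_N)=0$. On functions of these variables the $H^1(\mu)$ norm dominates $\tn\cdot\tn$. We approximate $u$ in $H^1(\mu)$ by smooth compactly supported functions with zero conditional mean, as follows. First multiply $u$ by a cutoff in the two boundary variables. Then replace it by
$$
\eta\,\Big(u-\frac{\mu(\eta u|\mathcal G_N)}{\mu(\eta|\mathcal G_N)}\Big),
$$
where $\eta$ is a cutoff in the interior variables. As $\eta$ increases to $1$, the ratio tends to $0$ in $C^1$.

Multiplied by the conditional Gibbs density, such a function has zero integral over the interior variables. It is therefore the divergence, in these variables, of a smooth compactly supported vector field. Dividing by the density, we obtain the form $\sum_{|z|\le N}\partial_z^*g_z$ with $g_z\in\cC_r$.

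{\bf Step 2.} Let $g\in\cC_r$, and let $I$ be an interval of $N$ sites on which $g$ does not depend. Put $\sigma_I=N^{-1}\sum_{y\in I}\sigma_y$. The difference $\partial_z^*g-\partial_y^*g$ is a telescoping sum of terms $\pm\delta_x^*g$. So, modulo such terms, $T\partial_z^*g$ equals
$$
\sigma_Ig=\mu(g)\sigma_I+\sigma_I\bar g .
$$
We have $\tn\sigma_I-r_0\tn=0$, because $\sigma_I-r_0$ is a gradient. By \eqref{avg}, $\|\sigma_I\bar g\|_*\to0$ as $N\to+\infty$. Moreover
$$
(\sigma_I\bar g)'=\sum_x\tau_x\sigma_I\;\partial_{r_0}\tau_xg+\sum_{|x|\le1}\partial_{r_0}\sigma_x\;\frac1N\sum_{y\in I}\tau_{x-y}\bar g .
$$
Both sums over $x$ have a bounded number of terms, and each term is $O(N^{-1/2})$ in $L^2$ by Lemma \ref{static}.

Thus $f$ is a limit of functions $\alpha r_0+\sum_x\delta_x^*g_x$. Integration by parts gives $T\mu(f')=\lla\sigma_0,f\rra=\lla r_0,f\rra$. This functional is continuous for $\tn\cdot\tn$, it vanishes on each $\delta_x^*g$, and it equals $T$ on $r_0$. Hence $\alpha\to\mu(f')$. \qed

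\subsection*{The proof of Lemma \ref{ergodic}}

The functions $r_0,p_0,e_0$ are orthogonal to $\cN$ and to each other, and they have positive seminorms. It suffices to show that the orthogonal complement of $\cN$, in the completion of $\cC$, has dimension at most three. So let $\ell$ be a linear functional on $\cC$, continuous for $\|\cdot\|_*$, which vanishes on $\cN$ and on $r_0$, $p_0$ and $p_0^2$. We show that $\ell=0$.

The functional $\ell$ vanishes on constants. It is invariant under shifts and under finite permutations of the momenta. Let $\phi$ be a centered polynomial of one variable, and suppose that $h\in\cC$ does not depend on $p_x$. Then $\ell(\phi(p_x)\bar h)=\ell(\phi(p_y)\bar h)$ for all distant $y$. Averaging over $y$ and using \eqref{avg}, we see that this number is zero. Hence
\begin{equation}\label{fact}
\ell\big(\phi(p_x)h\big)=\mu(h)\,\ell\big(\phi(p_0)\big).
\end{equation}

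For $g\in\cC_r$, writing $\dot\phi$ for the derivative of $\phi$, we have
$$
A\big(\phi(p_0)g\big)=\dot\phi(p_0)(\sigma_0-\sigma_{-1})g+p_0\phi(p_0)\,\delta_0g+\sum_{y\ne0}\phi(p_0)\,p_y\,\delta_yg .
$$
Apply $\ell$. The last sum contributes zero, by \eqref{fact}. In the first two terms use \eqref{fact} and the identities $\mu(p_0\phi)=T\mu(\dot\phi)$ and $\mu((\sigma_0-\sigma_{-1})g)=-T\mu(\delta_0g)$. This gives
\begin{equation}\label{id}
T\mu(\dot\phi)\,\ell(\delta_0^*g)=\mu(\delta_0g)\,\ell\big(p_0\phi(p_0)-T\dot\phi(p_0)\big).
\end{equation}

With $\phi(p)=p$ we obtain $\ell(\delta_0^*g)=0$. By Lemma \ref{approx}, $\ell$ vanishes on $\cC_r$. Next take $g=r_0$ in \eqref{id}, and let $\phi$ be the Hermite polynomial of degree $j\ge1$ for the variance $T$. We find that $\ell$ vanishes on the Hermite polynomial of degree $j+1$ in $p_0$. Since also $\ell(p_0)=0$, it vanishes on all polynomials in $p_0$. By \eqref{fact}, it vanishes on every product of a function in $\cC_r$ and of Hermite polynomials in the momenta. These products span $\cC$. \qed

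\begin{thebibliography}{99}

\bibitem{bbo} G. Basile, C. Bernardin, S. Olla, Thermal conductivity for a momentum conservative model, Comm. Math. Phys. 287 (2009).

\bibitem{bos} G. Basile, S. Olla, H. Spohn, Energy transport in stochastically perturbed lattice dynamics, Arch. Ration. Mech. Anal. 195 (2010).

\bibitem{bg} C. Bernardin, P. Gon\c calves, Anomalous fluctuations for a perturbed Hamiltonian system with exponential interactions, Comm. Math. Phys. 325 (2014).

\bibitem{bgj} C. Bernardin, P. Gon\c calves, M. Jara, 3/4-fractional superdiffusion in a system of harmonic oscillators perturbed by a conservative noise, Arch. Ration. Mech. Anal. 220 (2016).

\bibitem{bgjs} C. Bernardin, P. Gon\c calves, M. Jara, M. Simon, Nonlinear perturbation of a noisy Hamiltonian lattice field model: universality persistence, Comm. Math. Phys. 361 (2018).

\bibitem{br} T. Brox, H. Rost, Equilibrium fluctuations of stochastic particle systems: the role of conserved quantities, Ann. Probab. 12 (1984).

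\bibitem{ek} S. Ethier, T. Kurtz, Markov Processes: Characterization and Convergence, Wiley, 1986.

\bibitem{ffl} J. Fritz, T. Funaki, J. L. Lebowitz, Stationary states of random Hamiltonian systems, Probab. Theory Related Fields 99 (1994).

\bibitem{gh} P. Gon\c calves, K. Hayashi, Derivation of anomalous behavior from interacting oscillators in the high-temperature regime, Comm. Math. Phys. 403 (2023).

\bibitem{gj} P. Gon\c calves, M. Jara, Nonlinear fluctuations of weakly asymmetric interacting particle systems, Arch. Ration. Mech. Anal. 212 (2014).

\bibitem{ho} K. Hayashi, S. Olla, Nonlinear fluctuations for a chain of weakly anharmonic oscillators with stochastic perturbation, arXiv:2510.12922.

\bibitem{jk} M. Jara, T. Komorowski, Limit theorems for some continuous-time random walks, Adv. in Appl. Probab. 43 (2011).

\bibitem{jko1} M. Jara, T. Komorowski, S. Olla, Limit theorems for additive functionals of a Markov chain, Ann. Appl. Probab. 19 (2009).

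\bibitem{jko2} M. Jara, T. Komorowski, S. Olla, Superdiffusion of energy in a chain of harmonic oscillators with noise, Comm. Math. Phys. 339 (2015).

\bibitem{mmm} A. Mellet, S. Mischler, C. Mouhot, Fractional diffusion limit for collisional kinetic equations, Arch. Ration. Mech. Anal. 199 (2011).

\bibitem{mw} E. W. Montroll, G. H. Weiss, Random walks on lattices II, J. Math. Phys. 6 (1965).

\bibitem{os} S. Olla, M. Sasada, Macroscopic energy diffusion for a chain of anharmonic oscillators, Probab. Theory Related Fields 157 (2013).

\bibitem{ox} S. Olla, L. Xu, Equilibrium fluctuation for an anharmonic chain with boundary conditions in the Euler scaling limit, arXiv:1808.00306.

\bibitem{spohn} H. Spohn, Nonlinear fluctuating hydrodynamics for anharmonic chains, J. Stat. Phys. 154 (2014).

\bibitem{wrgv} Y.-P. Wang, J. Ren, S. Gopalakrishnan, R. Vasseur, Superdiffusive transport in chaotic quantum systems with nodal interactions, Phys. Rev. Lett. (2025).

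\end{thebibliography}

\end{document}
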